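# Contraction semigroups on $L^p$ have a bounded $H^\infty$ calculus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the negative generator of every contraction semigroup on $L^p$, $1<p<\infty$, has a bounded $H^\infty$ calculus on every sector of angle greater than $\pi/2$. No positivity is assumed and no dilation is used. The same holds for positive, and for completely contractive, contraction semigroups on noncommutative $L^p$-spaces. In particular we obtain the optimal angle for symmetric quantum Markov semigroups. In the opposite direction, for each $p\ne2$ we construct a contraction semigroup on $L^p[0,1]$ that is analytic of angle $\pi/2$ and fails maximal regularity.

## 1. Introduction

Spaces are complex, $1<p<\infty$, and $p'$ is the conjugate exponent. Put $\Sigma_\theta=\{z\neq0:|\arg z|<\theta\}$. Let $H_0^\infty(\Sigma_\theta)$ consist of the bounded holomorphic functions on $\Sigma_\theta$ with polynomial decay at $0$ and $\infty$.

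Let $T_t=e^{-tA}$ be a bounded $C_0$-semigroup, and let $\omega(A)\le\pi/2$ be the sectoriality angle of $A$. For $\theta>\omega(A)$, the operator $A$ has a *bounded $H^\infty(\Sigma_\theta)$ calculus* if
$$\|f(A)\|\le C\sup_{\Sigma_\theta}|f|,\qquad f\in H_0^\infty(\Sigma_\theta).\tag{1}$$
The infimum of such $\theta$ is $\omega_H(A)$. The R-sectoriality angle is $\omega_R(A)$. See [HNVW, Chapter 10] for these notions.

### Previous results

On $L^p(\Omega)$ with $p\neq2$, estimate (1) is classical for $\theta>\pi/2$ when the $T_t$ are dominated by positive contractions. The proof combines the Akcoglu–Fendler dilation with Coifman–Weiss transference [HNVW]. Weis [We] showed that bounded analytic semigroups of positive contractions have maximal regularity. For symmetric semigroups that are contractive on all $L^p$, Carbonaro and Dragičević [CD] obtained the optimal angle $\phi_p=\arcsin|1-2/p|$.

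General contraction semigroups have no such dilation. Whether they have a bounded $H^\infty$ calculus, or bounded imaginary powers, or maximal regularity in the analytic case, is Problem 3 of Fackler's survey [Fa]. Le Merdy observed in 1999 that a bounded calculus would follow from Matsaev's conjecture (see [Fa]), but Drury [Dr] disproved that conjecture for $p=4$. Problem 1 of [Fa] asks whether $\omega_R(A)=\omega(A)$ for R-sectorial operators on $L^p$. A counterexample was known on a subspace of $L^p$ [KLW].

On noncommutative $L^p$-spaces, dilations fail even for completely positive maps [JL, HM]. Le Merdy and Zadeh [LZ] showed that they fail for a unital completely positive Fourier multiplier on the symmetric group $S_3$. The general results on the $H^\infty$ calculus in this setting rest on dilations [JLX, Ar], including one announced by Junge, Ricard and Shlyakhtenko for symmetric Markov semigroups. In the symmetric case they give the angle $\pi|1/2-1/p|$. Ghorui, Hong and Ray [GHR] recently proved Akcoglu's maximal ergodic inequality for positive contractions without dilations. Here we remove dilations from the functional calculus.

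### New results

**Theorem A.** Let $e^{-tA}$ be a $C_0$-semigroup of contractions on $L^p(\Omega)$, or on a closed subspace of it. Then (1) holds for every $\theta\in(\pi/2,\pi)$, with $C$ depending only on $p$ and $\theta$.

In particular, $A$ has bounded imaginary powers if it is injective.

**Theorem B.** Let $(M,\tau)$ be a semifinite von Neumann algebra. The conclusion of Theorem A holds for a $C_0$-semigroup of contractions $(T_t)$ on $L^p(M)$ in each of the following cases:

1. every $T_t$ is positive;
2. every $T_t\otimes\mathrm{id}_{M_2}$ is contractive on $L^p(M\otimes M_2)$;
3. $p$ or $p'$ is an even integer.

**Theorem C.** For every $p\ne2$ there is a $C_0$-semigroup on $L^p[0,1]$ with $\|e^{-tA}\|\le e^{-t}$ such that
$$\omega(A)=0,\qquad \omega_R(A)=\omega_H(A)=\pi/2 .$$
It is bounded analytic of angle $\pi/2$ and does not have maximal regularity.

Theorems A and C settle Problem 3 of [Fa]. Theorem C also answers Problem 1 negatively, even for contraction semigroups.

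**Corollary D.**

1. If $e^{-zA}$ is an analytic $C_0$-semigroup on $L^p(\Omega)$, contractive for all $z\in\Sigma_\phi$, where $0<\phi<\pi/2$, then $\omega_H(A)\le\pi/2-\phi$ and $A$ has maximal regularity. The same holds on $L^p(M)$ if $e^{-zA}\otimes\mathrm{id}_{M_2}$ is contractive for $z\in\Sigma_\phi$.
2. If $(T_t)$ acts consistently as a $C_0$-semigroup of contractions on all $L^p(M)$, $1<p<\infty$, then $\omega_H(A)\le\pi/2$ on each of them.
3. If in addition each $T_t$ is selfadjoint on $L^2(M)$ and $T_t\otimes \mathrm{id}_{M_2}$ is contractive for all $p$, then $\omega_H(A)\le\phi_p$ on $L^p(M)$.

Part 2 covers all the noncommutative diffusion semigroups of [JLX]. It also covers $A=I-T$ for every trace preserving unital completely positive map $T$, dilatable or not. Part 3 covers all trace-symmetric quantum Markov semigroups, and its angle is optimal already in the commutative case [CD].

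We do not decide whether Theorem B holds with none of its three hypotheses.

### Method

We replace the usual square function by an integral of the Taylor remainder of $\|\cdot\|_p^p$. Contractivity alone makes this integral comparable to $\|x\|_p^p$. The remainder has a base point and an increment. Bounded holomorphic functions of $A$ act boundedly on the increment, and a perturbation argument handles the base point.

Related integrals occur in the Hardy–Stein identities of [BBL] and in the heat-flow method of [CD]. The telescoping in Lemma 2 follows Pisier's martingale cotype argument, as adapted to semigroups in [HN]. The last step for $p\le2$ is modelled on P. Stein's proof of the M. Riesz theorem [St].

Besides standard facts on noncommutative $L^p$-spaces [PX], we use three cited results. They are needed only for Theorem C and Corollary D.

* **[KW]** On a UMD space, a sectorial operator with dense range and a bounded $H^\infty$ calculus satisfies $\omega_R(A)=\omega_H(A)$.
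* **[We]** On a UMD space, a bounded analytic semigroup has maximal regularity if and only if $\{is(is+A)^{-1}:s\in\mathbb R\setminus\{0\}\}$ is R-bounded.
* **[Kr]** If $S$ is selfadjoint on $L^2(\Omega)$ and contractive on $L^1$ and $L^\infty$, then $\int (g-Sg)\,\bar g|g|^{p-2}\in\overline{\Sigma_{\phi_p}}$ for $p\neq2$ and $g\in L^p$. We use this only for finite $\Omega$.

## 2. A nonlinear square function

On a commutative or noncommutative $L^p$-space put
$$\Phi(u)=\tfrac1p\|u\|_p^p,\qquad Ju=u|u|^{p-2},\qquad \langle a,v\rangle=\operatorname{Re}\tau(a^*v).$$
The function $\Phi$ is convex and $C^1$, with derivative $\langle Ju,\cdot\rangle$. Define
$$D(u;v)=\Phi(u+v)-\Phi(u)-\langle Ju,v\rangle .$$
This is nonnegative, continuous, convex in $v$, and zero at $v=0$.

Constants in $\lesssim$ and $\approx$ depend only on $p$ and on the fixed angles and rational functions involved. With $r=\max(p,2)$, we have
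$$D(u;\lambda v)\lesssim(1+|\lambda|)^rD(u;v)\qquad(\lambda\in\mathbb C),\tag{D1}$$
$$D(u+h;v)\lesssim D(u;v)+D(u;h).\tag{D2}$$
Convexity and (D1) also give $D(u;v+w)\lesssim D(u;v)+D(u;w)$.

In the commutative case these properties are elementary. The real Hessian of $|z|^p/p$ has eigenvalues $|z|^{p-2}$ and $(p-1)|z|^{p-2}$, so Taylor's formula gives
$$D(u;v)\approx\int_\Omega(|u|+|v|)^{p-2}|v|^2 .\tag{2}$$
This implies (D1). For (D2), note that the integrand increases with $|v|$. Replace $|v|$ by $b=\max(|v|,|h|)$ and use $|u+h|+b\approx|u|+b$. The noncommutative case is Lemma 6 below.

In the rest of this section, $X$ is a closed subspace of either kind of $L^p$-space, $e^{-tA}$ is a contraction semigroup on $X$, and $\theta\in(\pi/2,\pi)$ is fixed.

### Reduction to bounded generators

For $\eta>0$ put $A_\eta=\eta+A(1+\eta A)^{-1}$. Then
$$e^{-tA_\eta}=e^{-\eta t-t/\eta}\exp\big(\tfrac t\eta(1+\eta A)^{-1}\big)$$
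has norm at most $e^{-\eta t}$, and it inherits hypotheses 1 and 2 of Theorem B.

For $\operatorname{Re}z<0$ we have $\|(z-A_\eta)^{-1}\|\le|\operatorname{Re}z|^{-1}$. Since $A_\eta x\to Ax$ on the domain of $A$ as $\eta\to0$, these resolvents converge strongly to $(z-A)^{-1}$. By dominated convergence, $f(A_\eta)\to f(A)$ strongly for $f\in H_0^\infty(\Sigma_\theta)$.

We may therefore assume in Sections 2–4 that **$A$ is bounded, with spectrum in the open right half-plane**. The Riesz–Dunford calculus then defines $g(A)$ for all $g\in H^\infty(\Sigma_\theta)$.

### The basic estimates

For $x\in X$ and $t>0$ write
$$x_t=(1+tA)^{-1}x .$$
Let $\mathcal R$ be the set of rational functions that vanish at $0$ and $\infty$ and have all their poles in $\{\operatorname{Re}z<0\}$. For $\psi\in\mathcal R$ put
$$\mathcal E_\psi(y,x)=\int_0^\infty D\big(y_t;\psi(tA)x\big)\frac{dt}t .$$

**Lemma 1 (change of scale).** For $y\in X$, $\sigma>0$, $0<\delta\le1$ and continuous $v:(0,\infty)\to X$,
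$$\int_0^\infty D(y_{\sigma t};v(t))\frac{dt}t\lesssim \delta^{1-r}\int_0^\infty D(y_t;v(t))\frac{dt}t+\delta\,|\log\sigma|\,\Phi(y).$$

*Proof.* For $s<t$ we have $y_s-y_t=\frac{t-s}{s}\big(I-(1+sA)^{-1}\big)y_t$. Since $(1+sA)^{-1}$ is a contraction, $\langle Jy_t,y_s-y_t\rangle\ge0$. Hence
$$D(y_t;y_s-y_t)\le\Phi(y_s)-\Phi(y_t).$$
By (D1) and (D2), $D(y_s;y_t-y_s)$ has the same bound up to a constant. In particular $\Phi(y_t)$ decreases from $\Phi(y)$ to $0$, and Frullani's formula gives
$$\int_0^\infty|\Phi(y_{\sigma t})-\Phi(y_t)|\frac{dt}t=|\log\sigma|\,\Phi(y).\tag{3}$$
By convexity, (D2) and (D1),
$$D(y_{\sigma t};v)\le\delta D(y_{\sigma t};v/\delta)\lesssim\delta^{1-r}D(y_t;v)+\delta D(y_t;y_{\sigma t}-y_t).$$
Integrate and use (3). ∎

**Lemma 2 (upper estimate).** For every $\psi\in\mathcal R$, $\ \mathcal E_\psi(x,x)\lesssim\Phi(x)$.

*Proof.* Suppose first that the poles of $\psi$ lie in $\{\operatorname{Re}z<-1\}$. The probability measure $\mu=\frac12\delta_0+\frac12e^{-s}ds$ on $[0,\infty)$ has Laplace transform $(1+z/2)/(1+z)$. Thus
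$$x_t=\int T_{st}\,x_{t/2}\,d\mu(s).$$

By partial fractions, $(1+z/2)\psi(z)$ is the Laplace transform of a complex measure whose variation is at most $K\mu$, where $K=K(\psi)$. Its total mass is $\psi(0)=0$. Write it as $K(\mu_1+i\mu_2)$, where each $\mu_k$ is real, has mass zero, and satisfies $|\mu_k|\le\mu$. Put $v_k=\int T_{st}x_{t/2}\,d\mu_k(s)$, so that $\psi(tA)x=K(v_1+iv_2)$.

The measures $\mu\pm\mu_k$ are probability measures, so $\|x_t\pm v_k\|\le\|x_{t/2}\|$. Therefore
$$D(x_t;v_k)+D(x_t;-v_k)=\Phi(x_t+v_k)+\Phi(x_t-v_k)-2\Phi(x_t)\le2\big(\Phi(x_{t/2})-\Phi(x_t)\big).$$
The claim follows from (D1) and (3).

For general $\psi$, choose $\sigma>0$ so small that $\psi(\sigma\,\cdot)$ has its poles in $\{\operatorname{Re}z<-1\}$. Then $\mathcal E_\psi(x,x)=\int_0^\infty D(x_{\sigma t};\psi(\sigma tA)x)\,dt/t$. Apply Lemma 1 with $\delta=1$ and the first case. ∎

For $\operatorname{Re}\omega<0$ let $\psi_\omega(z)=z/(z-\omega)^2\in\mathcal R$.

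**Lemma 3 (lower estimate).** $\Phi(x)\lesssim\mathcal E_{\psi_{-1}}(x,x)$.

*Proof.* Let $\varphi(z)=(1+3z)/(1+z)^2$, so that $\varphi'(z)=(1-3z)/(1+z)^3$. The point of this choice is that $\varphi(0)=\varphi'(0)=1$. Put
$$a=\varphi(tA)x,\qquad b=\varphi'(tA)x,\qquad c=tAb,\qquad d=\psi_{-1}(tA)x .$$
Then
$$t\,\partial_ta=c,\qquad a=x_t+2d,\qquad b-a+c=-6d.$$
Contractivity gives $\langle Jb,Ab\rangle\ge0$. Hence
$$\begin{aligned}-t\,\partial_t\Phi(a)=-\langle Ja,c\rangle&\le\langle Jb-Ja,c\rangle\\&=D(a;b-a+c)-D(a;b-a)-D(b;c)\\&\le D(x_t+2d;-6d)\lesssim D(x_t;d).\end{aligned}$$
Integrate against $dt/t$, noting that $a\to x$ as $t\to0$ and $a\to0$ as $t\to\infty$. ∎

For $\pi/2<\nu<\theta$ put
$$N_\nu(y,x)=\sum_{\omega\in\{-1,\,e^{i\nu},\,e^{-i\nu}\}}\mathcal E_{\psi_\omega}(y,x).$$

**Lemma 4 (multipliers).** Let $\psi\in\mathcal R$ have no pole in $\overline{\Sigma_\nu}$. For each $\delta>0$ there is $C_\delta=C(\delta,p,\nu,\psi)$ such that
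$$\mathcal E_\psi(y,g(A)x)\le C_\delta N_\nu(y,x)+\delta\,\Phi(y)$$
for all $x,y\in X$ and all $g\in H^\infty(\Sigma_\theta)$ with $|g|\le2$.

*Proof.* Let $\rho(s)=\min(s,1/s)$. Fix $t>0$ and put $h(z)=\psi(z)g(z/t)$. Then $|h(z)|\lesssim\rho(|z|)$ on $\overline{\Sigma_\nu}\setminus\{0\}$, uniformly in $t$. Let $c=\int_0^\infty h(s)\,ds/s$, so that $|c|\lesssim1$.

Since $\int_0^\infty\psi_{-1}(s)\,ds/s=1$, Cauchy's theorem shows that $(h-c\psi_{-1})(\zeta)\,d\zeta/\zeta$ has integral zero along every ray of the closed sector. Hence
$$H(z)=\int_0^z(h-c\psi_{-1})(\zeta)\frac{d\zeta}\zeta$$
also satisfies $|H(z)|\lesssim\rho(|z|)$. For $z\in\Sigma_\nu$, Cauchy's formula gives
$$h(z)-c\psi_{-1}(z)=zH'(z)=\frac1{2\pi i}\int_{\partial\Sigma_\nu}\frac{zH(\zeta)}{(\zeta-z)^2}\,d\zeta=\sum_{\omega=e^{\pm i\nu}}\int_0^\infty m_\omega(s)\psi_\omega(sz)\frac{ds}s .$$
Here we substituted $\zeta=\omega/s$, and $|m_\omega(s)|\lesssim\rho(s)$ uniformly in $t$.

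The integrals converge locally uniformly, so we may substitute $z=tA$. Apply (D1) and Jensen's inequality for the probability measure $\rho(s)\,ds/(2s)$:
$$D\big(y_t;\psi(tA)g(A)x\big)\lesssim D\big(y_t;\psi_{-1}(tA)x\big)+\sum_{\omega=e^{\pm i\nu}}\int_0^\infty\rho(s)D\big(y_t;\psi_\omega(stA)x\big)\frac{ds}s .$$
Integrate against $dt/t$, replace $t$ by $t/s$ in the last term, and use Lemma 1 with $\sigma=1/s$. Since $\int_0^\infty\rho(s)(1+|\log s|)\,ds/s<\infty$, the result follows. ∎

Fix $\pi/2<\nu'<\nu<\theta$, depending only on $\theta$, and write $N=N_\nu$.

**Proposition 5.** If $g\in H^\infty(\Sigma_\theta)$ and $|g|\le2$, then for all $x,y\in X$,
$$\Phi(g(A)x)\lesssim N(g(A)x,x),\tag{4}$$
$$N(y,g(A)y)\lesssim\Phi(y).\tag{5}$$

*Proof.* For $y=g(A)x$, Lemmas 3 and 4 give $\Phi(y)\lesssim C_\delta N(y,x)+\delta\Phi(y)$. Taking $\delta$ small proves (4).

The three functions $\psi_\omega$ that define $N$ have no pole in $\overline{\Sigma_{\nu'}}$. So Lemma 4, applied with $\nu'$, gives $N(y,g(A)y)\lesssim N_{\nu'}(y,y)+\Phi(y)$. Now (5) follows from Lemma 2. ∎

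## 3. Proof of Theorem A

Let $|f|\le1$ on $\Sigma_\theta$, let $x\in X$, and put $w=f(A)x$. We must show that $\Phi(w)\lesssim\Phi(x)$.

**The case $p\le2$.** For $a,b\in\mathbb C$ there is $\vartheta_0$ such that $|a+e^{i\vartheta}b|\ge|a|\,|\sin(\vartheta-\vartheta_0)|$ for all $\vartheta$. As $p>1$, the function $|\sin\vartheta|^{p-2}$ is integrable over a period. Thus (2) gives
$$\int_0^{2\pi}D(x_t+e^{i\vartheta}w_t;v)\,d\vartheta\lesssim D(x_t;v)\qquad\text{for all }v.$$
Use convexity, then (4) with $g=1+e^{i\vartheta}f$, then this estimate, and finally (5) with $g=1$:
$$\Phi(w)\le\frac1{2\pi}\int_0^{2\pi}\Phi(x+e^{i\vartheta}w)\,d\vartheta\lesssim\int_0^{2\pi}N(x+e^{i\vartheta}w,x)\,d\vartheta\lesssim N(x,x)\lesssim\Phi(x).$$

**The case $p>2$.** Let $0<\varepsilon\le1/2$, and put $y^j=jx+\varepsilon w$ for integers $j\ge1$. The implicit constants below do not depend on $\varepsilon$. Since $\varepsilon w=2y^1-y^2$, formula (2) gives, with $m=2$,
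$$\varepsilon^{p-2}D(w_t;v)\lesssim\sum_{j=1}^mD(y^j_t;v)\qquad\text{for all }v.\tag{6}$$
Moreover $x=g_j(A)y^j$, where $g_j=1/(j+\varepsilon f)$ satisfies $|g_j|\le2$. By (4), (6) and (5),
$$\varepsilon^{p-2}\Phi(w)\lesssim\varepsilon^{p-2}N(w,x)\lesssim\sum_{j=1}^mN(y^j,x)\lesssim\sum_{j=1}^m\Phi(y^j)\lesssim\Phi(x)+\varepsilon^p\Phi(w).\tag{7}$$
Thus $\Phi(w)\le C\varepsilon^{2-p}\Phi(x)+C\varepsilon^2\Phi(w)$, with $C=C(p,\theta)$. Choose $\varepsilon$ so that $C\varepsilon^2\le1/2$. ∎

## 4. Noncommutative $L^p$-spaces

For $p>2$ put
$$Q_u(v)=\tau(|u|^{p-2}v^*v)+\tau(|u^*|^{p-2}vv^*).$$
For $p<2$ and $h\in L^{p'}(M)$ put
$$E_u(h)=\tau(|u|^{2-p}h^*h)+\tau(|u^*|^{2-p}hh^*)+\|h\|_{p'}^{p'},\qquad E_u^*(v)=\sup_h\big(\langle h,v\rangle-E_u(h)\big).$$

**Lemma 6.** Properties (D1) and (D2) hold on $L^p(M)$. Moreover,
$$D(u;v)\approx Q_u(v)+\|v\|_p^p\quad(p>2),\qquad\quad D(u;v)\approx E_u^*(v)\quad(p<2).\tag{8}$$

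*Proof.* The case $p=2$ is trivial. Let $V(u)=u|u|^{p/2-1}$ be the Mazur map into $L^2(M)$. We first prove
$$D(u;v)\approx\|V(u+v)-V(u)\|_2^2\tag{9}$$
for all $p$, together with (8) for $p>2$.

By density and continuity we may assume that $u,v$ are bounded and $\tau(1)<\infty$. Replacing each element $z$ by $\left(\begin{smallmatrix}0&z\\z^*&0\end{smallmatrix}\right)$ doubles every quantity involved. So we may also assume that $u,v$ are selfadjoint.

Put $a=u+v$. Left multiplication by $a$ and right multiplication by $u$ commute on $L^2(M)$. Their joint spectral measure at the vector $1$ is a positive measure $\mu$ on $\mathbb R^2$ with $\tau(F(a)G(u))=\int F(s)G(t)\,d\mu(s,t)$. By the scalar case of (2),
$$D(u;v)=\int\Big(\frac{|s|^p-|t|^p}p-t|t|^{p-2}(s-t)\Big)d\mu\approx\int(|s|+|t|)^{p-2}(s-t)^2\,d\mu .\tag{10}$$
The last integrand is comparable to $(V(s)-V(t))^2$. This proves (9).

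*The case $p>2$.* Put $\alpha=p-2$. By (10),
$$D(u;v)\approx\tau(|a|^\alpha v^2)+\tau(|u|^\alpha v^2).$$
Clarkson's inequality $\Phi(u+v/2)+\Phi(v/2)\le\frac12(\Phi(u+v)+\Phi(u))$ gives $\Phi(v/2)\le\frac12D(u;v)$. This proves the lower bound for $D$ in (8).

For the upper bound define, for $k\in\mathbb Z$,
$$e_k=1_{(2^k,\infty)}(|a|),\qquad f_k=1_{[0,2^{k-1}]}(|u|),\qquad c_k=f_ke_kf_k .$$
Since $e_k\le2c_k+2(1-f_k)$, we have the operator inequality
$$|a|^\alpha\lesssim\sum_k2^{k\alpha}e_k\lesssim|u|^\alpha+\sum_k2^{k\alpha}c_k .$$
For $\delta>0$, use $0\le c_k\le1$ and $v^2\le\delta^24^k+v^21_{(\delta2^k,\infty)}(|v|)$ to obtain
$$\sum_k2^{k\alpha}\tau(c_kv^2)\lesssim\delta^2\sum_k2^{kp}\tau(e_kf_k)+\delta^{-\alpha}\|v\|_p^p .$$
By (10),
$$\sum_k2^{kp}\tau(e_kf_k)\lesssim\int_{|s|>2|t|}|s|^p\,d\mu\lesssim D(u;v).$$
Hence $D(u;v)\lesssim Q_u(v)+\delta^2D(u;v)+\delta^{-\alpha}\|v\|_p^p$. Taking $\delta$ small proves (8), and (D1) follows.

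*The case $p<2$.* Let $u,v$ be arbitrary again, and let $D_{p'}$ denote the remainder on $L^{p'}(M)$. The functions $\|\cdot\|_p^p/p$ and $\|\cdot\|_{p'}^{p'}/p'$ are Legendre conjugate. It follows that
$$D(u;v)=\sup_h\big(\langle h,v\rangle-D_{p'}(Ju;h)\big).$$
Since $(p-1)(p'-2)=2-p$, the previous case gives $D_{p'}(Ju;h)\approx E_u(h)$.

For $|\lambda|\ge1$ we have $E_u(\lambda h)\ge|\lambda|^2E_u(h)$, and hence $E_u^*(\lambda v)\le|\lambda|^2E_u^*(v)$. Together with convexity this gives, for each fixed $K>0$,
$$(KE_u)^*(v)=KE_u^*(v/K)\approx E_u^*(v),\tag{11}$$
with constants depending only on $K$. This proves (8) and (D1).

Finally, for every $p$, (9) and the triangle inequality in $L^2$ give
$$D(u+h;v)\lesssim D(u;h+v)+D(u;h).$$
Together with (D1), this proves (D2). ∎

The next lemma is a variant of Kato's theorem on fractional powers of accretive operators [Ka].

**Lemma 7.** If $p<2$, $u\ge0$ and $w=w^*$, then $D(u+iw;v)\lesssim D(u;v)$.

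*Proof.* By density, assume that $u,w$ are bounded. Let $\beta=2-p\in(0,1)$ and $z=u\pm iw$. It suffices to prove $u^\beta\lesssim|z|^\beta$ for both signs. Indeed, this gives $E_u\lesssim E_{u+iw}$, and (8) and (11) then apply.

For every vector $\xi$,
$$\|u^{1/2}\xi\|^2=\operatorname{Re}(z\xi,\xi)\le\|z\xi\|\,\|\xi\|.$$
Put $P_l=1_{(2^l,\infty)}(u)$ and $\xi_k=1_{(2^k,2^{k+1}]}(|z|)\xi$. The inequality shows that $P_l$ vanishes on $\ker z$ and that
$$\|P_l\xi_k\|\lesssim\min(1,2^{(k-l)/2})\|\xi_k\|.$$
The sequence $2^{j\beta/2}\min(1,2^{-j/2})$ is summable over $\mathbb Z$. Young's convolution inequality therefore gives
$$(u^\beta\xi,\xi)\approx\sum_l2^{l\beta}\|P_l\xi\|^2\lesssim\sum_k2^{k\beta}\|\xi_k\|^2\le(|z|^\beta\xi,\xi).\qquad∎$$

**Lemma 8.** Let $p>2$, and write $p/2-1=n+\gamma$ with $n$ an integer and $0\le\gamma<1$. Let $Y_\lambda=Y_0+\lambda Z\in L^p(M)$ for $\lambda\in\mathbb R$. Suppose that either $\gamma=0$, or
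$$|Y_0|^2\le2|Y_j|^2\quad\text{and}\quad|Y_0^*|^2\le2|Y_j^*|^2\qquad(1\le j\le n+1).$$
Then $D(Y_0;v)\lesssim\sum_{j=1}^{n+1}D(Y_j;v)$ for all $v$.

*Proof.* For even $n$, put $\Pi(Y)=(Y^*Y)^{n/2}$ and $Y^\sharp=Y$. For odd $n$, put $\Pi(Y)=Y(Y^*Y)^{(n-1)/2}$ and $Y^\sharp=Y^*$. With the convention $|Y|^0=1$,
$$\tau(|Y|^{p-2}v^*v)=\big\||Y^\sharp|^\gamma\,\Pi(Y)v^*\big\|_2^2 .$$
The function $F(\lambda)=|Y_0^\sharp|^\gamma\,\Pi(Y_\lambda)v^*$ is an $L^2$-valued polynomial of degree at most $n$. By Lagrange interpolation,
$$\|F(0)\|_2^2\lesssim\sum_{j=1}^{n+1}\|F(j)\|_2^2.$$
We also have $|Y_0^\sharp|^{2\gamma}\le2|Y_j^\sharp|^{2\gamma}$. This is trivial if $\gamma=0$, and otherwise follows from the operator monotonicity of $s\mapsto s^\gamma$. Hence
$$\tau(|Y_0|^{p-2}v^*v)\lesssim\sum_{j=1}^{n+1}\tau(|Y_j|^{p-2}v^*v).$$
Apply the same argument to the adjoints and use (8). ∎

### Proof of Theorem B

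The case $p=2$ is contained in Theorem A. Taking adjoints for the pairing $\tau(a^*b)$ exchanges $p$ and $p'$, and it preserves each hypothesis and the conclusion. By Lemma 6, all of Section 2 applies. Let $|f|\le1$ on $\Sigma_\theta$ and $w=f(A)x$.

*Case 1.* We may assume that $p<2$. By linearity we may also assume that $x\ge0$ and $f(\bar z)=\overline{f(z)}$. Then $x_t\ge0$, while $w$ and $w_t$ are selfadjoint. By (4) with $g=1+if$, Lemma 7 and (5),
$$\Phi(w)\le\Phi(x+iw)\lesssim N(x+iw,x)\lesssim N(x,x)\lesssim\Phi(x).$$

*Case 3.* We may assume that $p>2$ is even. By (8), $\varepsilon^{p-2}D(w_t;v)\lesssim D(\varepsilon w_t;v)$. Lemma 8 with $\gamma=0$ now gives (6) with $m=n+1$. So (7) holds, and we conclude as before.

*Case 2.* We may assume that $p>2$. Let $e,e'\in M_2$ be the orthogonal projections onto $\mathbb C(1,0)$ and $\mathbb C(1,1)$. Then
$$\operatorname{tr}(ee')=\tfrac12,\qquad e(1-e')e=\tfrac12e,\qquad e'(1-e)e'=\tfrac12e'.$$
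Consider any $Y=a\otimes e+b\otimes e'$. Inserting $1\otimes(1-e')$ or $1\otimes(1-e)$ between $Y^*$ and $Y$ gives
$$|a\otimes e|^2\le2|Y|^2,\qquad|b\otimes e'|^2\le2|Y|^2.\tag{12}$$
The same inequalities hold for the adjoints.

Let $\tilde A=A\otimes\mathrm{id}$, and put $Y^j=jx\otimes e+\varepsilon w\otimes e'$ for $0<\varepsilon\le1/2$. For $\psi\in\mathcal R$ and $d=\psi(tA)x$, we have
$$\varepsilon^{p-2}D(w_t;d)\lesssim D(\varepsilon w_t\otimes e';\,d\otimes e)\lesssim\sum_{j=1}^{n+1}D(Y^j_t;\,d\otimes e)\lesssim\sum_{j=1}^{n+1}D\big(Y_t^j;\psi(t\tilde A)Y^j\big).$$
The first step uses (8). The second uses Lemma 8 and (12) for $Y^j_t$. The third uses (8) and (12) for $\psi(t\tilde A)Y^j$.

Now integrate against $dt/t$. Since $e^{-t\tilde A}$ is contractive, (4) and Lemma 2 give
$$\varepsilon^{p-2}\Phi(w)\lesssim\varepsilon^{p-2}N(w,x)\lesssim\sum_{j=1}^{n+1}\Phi(Y^j)\lesssim\Phi(x)+\varepsilon^p\Phi(w).$$
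Taking $\varepsilon$ small completes the proof. ∎

## 5. Proof of Corollary D

**Part 1.** The space is UMD, and it is the direct sum of $\ker A$ and $\overline{\operatorname{ran}A}$. By Theorem A or Theorem B(2), the operators $A$ and $e^{\pm i\phi}A$ all have $\omega_H\le\pi/2$. Restrict them to $\overline{\operatorname{ran}A}$.

By [KW], for small $\eta>0$ the family $\lambda(\lambda-A)^{-1}$ is R-bounded outside each of the two sectors $e^{\mp i\phi}\overline{\Sigma_{\pi/2+\eta}}$. It is therefore R-bounded outside their intersection $\overline{\Sigma_{\pi/2-\phi+\eta}}$. A second use of [KW] gives $\omega_H(A)=\omega_R(A)\le\pi/2-\phi$. Maximal regularity follows from [We].

**Part 2.** Interpolate the bounds for $f(A)$ given by Theorem B(3) on $L^{2k}(M)$ and $L^{(2k)'}(M)$, with $k$ large.

**Part 3.** The case $p=2$ is the spectral theorem. Let $p\neq2$ and $T=T_t\otimes\mathrm{id}_{M_2}$.

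By polar decomposition and spectral approximation, the finite sums $x=\sum_{j=1}^n s_jv_j$ are dense in $L^p(M\otimes M_2)$. Here $s_j>0$, and the $v_j$ are nonzero partial isometries with orthogonal initial projections of finite trace and orthogonal final projections.

Give the point $j$ the mass $\tau(v_j^*v_j)$. The map $\iota(g)=\sum_j g(j)v_j$ is isometric for every $L^q$-norm and commutes with $J$. Hence $\iota^*T\iota$ is selfadjoint on this finite measure space and contractive for every $q$. By [Kr],
$$\tau\big((Jx)^*(x-Tx)\big)\in\overline{\Sigma_{\phi_p}} .$$
By continuity this holds for all $x$.

Divide by $t$ and let $t\to0$. It follows that the numerical range of $A\otimes\mathrm{id}$ lies in $\overline{\Sigma_{\phi_p}}$. By the Lumer–Phillips theorem, $e^{-zA}\otimes\mathrm{id}$ is analytic and contractive on $\Sigma_{\pi/2-\phi_p}$. Part 1 now applies. ∎

## 6. Proof of Theorem C

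The three angles are preserved by taking adjoints on $L^p$, and so is R-boundedness. We may therefore assume that $1<p<2$.

We construct a contraction on $L^p$ that fixes the constants. On functions of mean zero it is quasinilpotent in $L^p$, but in $L^2$ it is a weighted shift with weights tending to $1$. An infinite tensor product then allows R-boundedness to detect the $L^2$ behaviour.

Put
$$d(s)=|1+s|^p-1-ps\quad(s\in\mathbb R),\qquad\kappa=p(p-1)/2 .$$
The function $d$ is nonnegative and strictly convex, and $d(s)\sim\kappa s^2$ as $s\to0$. There is a constant $C_p$ such that $\frac12|s|^p-C_p\le d(s)\le C_p|s|^p$.

**Lemma 9.** Let $I\subset[0,1]$ be an interval of positive length, and let $\eta>0$. There is a real simple function $g$ supported in $I$ such that
$$\int g=0,\qquad\|g\|_2=1,\qquad\|g\|_p\le\eta,\qquad\int d(cg)\le(1+\eta)\kappa c^2\quad\text{for all }c\in\mathbb R.$$

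*Proof.* The function $R(s)=(d(s)+d(-s))/(2\kappa s^2)$ is continuous and bounded on $(0,\infty)$. It tends to $1$ at $0$ and to $0$ at $\infty$. So $\{R>1+\eta/2\}$ lies in a compact interval $[s_0,s_1]\subset(0,\infty)$.

Choose an integer $L\ge2\|R\|_\infty/\eta$ and a large $\Lambda>s_1/s_0$. For $1\le l\le L$, let $g$ take each of the values $\pm\Lambda^l$ on a set of measure $\Lambda^{-2l}/(2L)$, and let $g=0$ elsewhere. For large $\Lambda$ these sets fit disjointly in $I$, and $\|g\|_p^p\le\Lambda^{p-2}\le\eta^p$. Clearly $\int g=0$ and $\|g\|_2=1$.

For $c\ne0$, at most one of the numbers $|c|\Lambda^l$ lies in $[s_0,s_1]$. Hence
$$\int d(cg)=\frac{\kappa c^2}L\sum_{l=1}^LR(|c|\Lambda^l)\le(1+\eta)\kappa c^2.\qquad∎$$

### Step 1: a contraction

Fix disjoint intervals $I_j\subset[0,1]$ of positive length, and put $a_j=1-2^{-j}$ for $j\ge1$. We construct real simple functions $f_j$, supported in $I_j$, with mean zero and $\|f_j\|_2=1$, such that
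$$\|f_j\|_{p'}\|f_{j+1}\|_p\le2^{-j},\tag{13}$$
$$\int d\Big(a_j\Big(\int hf_j\Big)f_{j+1}\Big)\le\int_{I_j}d(h)\qquad\text{for all real }h\in L^p.\tag{14}$$

Take $f_1$ from Lemma 9. Given $f_j$, define
$$\beta(c)=\inf\Big\{\int_{I_j}d(h):\ h\in L^p\text{ real},\ \int hf_j=c\Big\}.$$
This function is convex, and $\beta(0)=0$.

The Legendre transform of $d$ satisfies $d^*(k)=k^2/(4\kappa)+o(k^2)$ as $k\to0$. Since $f_j$ is bounded and $\|f_j\|_2=1$, Young's inequality gives
$$\beta(c)\ge2\kappa c^2-\int d^*(2\kappa cf_j)=\kappa c^2+o(c^2)\qquad(c\to0).$$
So there is $c_0>0$ such that $\beta(c)\ge a_j\kappa c^2$ for $|c|\le c_0$.

For $|c|\ge c_0$, convexity gives $\beta(c)\ge a_j\kappa c_0|c|$. Hölder's inequality gives $\beta(c)\ge\frac12|c|^p\|f_j\|_{p'}^{-p}-C_p$. Thus there is $b>0$ such that $\beta(c)\ge b|c|^p$ for $|c|\ge c_0$.

Now take $f_{j+1}$ from Lemma 9, applied to $I_{j+1}$, with $\eta$ so small that
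$$(1+\eta)a_j\le1,\qquad C_p\eta^p\le b,\qquad\eta\|f_j\|_{p'}\le2^{-j}.$$
Then (13) holds. Also
$$\int d(a_jcf_{j+1})\le\min(a_j\kappa c^2,\,b|c|^p)\le\beta(c)\qquad(c\in\mathbb R),$$
which is (14).

Define operators on $L^p[0,1]$ by
$$\mathbb Eh=\int h,\qquad Wh=\sum_{j\ge1}a_j\Big(\int hf_j\Big)f_{j+1},\qquad S=\mathbb E+W .$$
We have $\mathbb EW=W\mathbb E=0$. Since $\|f_k\|_p\|f_k\|_{p'}\ge1$, condition (13) gives
$$\|W^n\|\le\sum_j\|f_j\|_{p'}\|f_{j+n}\|_p\le\sum_j\prod_{k=j}^{j+n-1}2^{-k}\le2^{-n(n-1)/2}.$$
So $W$ is bounded and quasinilpotent on $L^p$.

For real $h$ of mean zero, (14) and the disjointness of supports give
$$\|S(1+h)\|_p^p=1+\int d(Wh)\le1+\int d(h)=\|1+h\|_p^p .$$
By homogeneity and density, $S$ is a contraction on real $L^p$. It is then a contraction on complex $L^p$, because $\|x\|_p^p$ is a constant multiple of $\int_0^{2\pi}\|\operatorname{Re}(e^{i\vartheta}x)\|_p^p\,d\vartheta$.

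### Step 2: the semigroup

Put $B=I-S$ and
$$U(z)=e^{-zB}=\mathbb E+e^{-z}e^{zW}(I-\mathbb E).$$
Then $U(z)1=1$, and $\|U(t)\|\le1$ for $t\ge0$. Quasinilpotence gives $\|e^{zW}\|\le C_\delta e^{\delta|z|}$ for every $\delta>0$. Also $\|U(z)-I\|=O(|z|)$ near $0$. So for each $\phi<\pi/2$,
$$\|U(z)\|\le1+C_\phi\min(|z|,|z|^{-1}),\qquad z\in\Sigma_\phi.\tag{15}$$

Let $\Omega=[0,1]^{\mathbb N}$ with product measure, so that $L^p(\Omega)$ is isometric to $L^p[0,1]$. Let $U_k$ and $B_k$ act in the $k$-th variable. By Fubini's theorem they have the same norms as $U$ and $B$. On the dense subspace of functions of finitely many variables, define
$$T(z)=e^{-z}\prod_{k\ge1}U_k(2^kz).$$
All but finitely many factors fix any given function of this kind.

By (15), $\|T(z)\|\le e^{4C_\phi}$ on $\Sigma_\phi$. Also $\|T(t)\|\le e^{-t}$ for $t\ge0$. Hence $T$ extends to a bounded analytic $C_0$-semigroup $e^{-zA}$ of angle $\pi/2$ on $L^p(\Omega)$. In particular $\omega(A)=0$. On functions of finitely many variables,
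$$A=I+\sum_k2^kB_k.$$

### Step 3: failure of R-boundedness

Suppose that $\{is(is+A)^{-1}:s>0\}$ is R-bounded. Fix $s>0$ and a finite linear combination $h$ of the $f_j$. Put
$$g=(is+B)h=(1+is-W)h.$$
Write $h^{(k)}$ for $h$ regarded as a function of the $k$-th variable. Then
$$i2^ks\,(i2^ks+A)^{-1}(g+2^{-k}h)^{(k)}=is\,h^{(k)}.$$
By R-boundedness and Khintchine's inequality there is $K$, independent of $s$, $h$ and $n$, such that
$$s\,\Big\|\Big(\frac1n\sum_{k=1}^n|h^{(k)}|^2\Big)^{1/2}\Big\|_p\le K\,\Big\|\Big(\frac1n\sum_{k=1}^n\big|(g+2^{-k}h)^{(k)}\big|^2\Big)^{1/2}\Big\|_p .$$
The functions $g$ and $h$ are bounded. Letting $n\to\infty$, the law of large numbers and dominated convergence give
$$s\|h\|_2\le K\|(1+is-W)h\|_2 .\tag{16}$$

Put $\zeta=(1+is)/|1+is|$ and
$$h_m=m^{-1/2}\sum_{j=m+1}^{2m}\zeta^{-j}f_j.$$
The $f_j$ are orthonormal and $Wf_j=a_jf_{j+1}$ with $a_j\to1$. Hence $\|h_m\|_2=1$ and $\|Wh_m-\zeta h_m\|_2\to0$. So (16) yields
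$$s\le K(|1+is|-1)\le Ks^2/2,$$
which is false for small $s$.

Thus the family is not R-bounded, and $\omega_R(A)\ge\pi/2$. By [We], $A$ does not have maximal regularity. Finally, Theorem A gives $\omega_H(A)\le\pi/2$, so [KW] gives $\omega_R(A)=\omega_H(A)=\pi/2$. ∎

## References

[Ar] C. Arhancet, *Dilations of semigroups on von Neumann algebras and noncommutative $L^p$-spaces*, J. Funct. Anal. 276 (2019).

[BBL] R. Bañuelos, K. Bogdan, T. Luks, *Hardy–Stein identities and square functions for semigroups*, J. London Math. Soc. 94 (2016).

[CD] A. Carbonaro, O. Dragičević, *Functional calculus for generators of symmetric contraction semigroups*, Duke Math. J. 166 (2017).

[Dr] S. W. Drury, *A counterexample to a conjecture of Matsaev*, Linear Algebra Appl. 435 (2011).

[Fa] S. Fackler, *Regularity properties of sectorial operators: counterexamples and open problems*, arXiv:1407.1142.

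[GHR] H. Ghorui, G. Hong, S. K. Ray, *Akcoglu's maximal ergodic theorem on non-commutative $L_p$-spaces*, arXiv:2612.15450.

[HM] U. Haagerup, M. Musat, *Factorization and dilation problems for completely positive maps on von Neumann algebras*, Comm. Math. Phys. 303 (2011).

[HN] T. Hytönen, A. Naor, *Heat flow and quantitative differentiation*, J. Eur. Math. Soc. 21 (2019).

[HNVW] T. Hytönen, J. van Neerven, M. Veraar, L. Weis, *Analysis in Banach Spaces, Vol. II*, Springer, 2017.

[JL] M. Junge, C. Le Merdy, *Dilations and rigid factorisations on noncommutative $L^p$-spaces*, J. Funct. Anal. 249 (2007).

[JLX] M. Junge, C. Le Merdy, Q. Xu, *$H^\infty$ functional calculus and square functions on noncommutative $L^p$-spaces*, Astérisque 305 (2006).

[Ka] T. Kato, *Fractional powers of dissipative operators*, J. Math. Soc. Japan 13 (1961).

[KLW] N. Kalton, E. Lorist, L. Weis, *Euclidean structures and operator theory in Banach spaces*, Mem. Amer. Math. Soc. 288 (2023).

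[Kr] C. Kriegler, *Analyticity angle for non-commutative diffusion semigroups*, J. London Math. Soc. 83 (2011).

[KW] N. Kalton, L. Weis, *The $H^\infty$-calculus and sums of closed operators*, Math. Ann. 321 (2001).

[LZ] C. Le Merdy, S. Zadeh, *Absolute dilation of Fourier multipliers*, arXiv preprint, 2025.

[PX] G. Pisier, Q. Xu, *Non-commutative $L^p$-spaces*, Handbook of the Geometry of Banach Spaces, Vol. 2, North-Holland, 2003.

[St] P. Stein, *On a theorem of M. Riesz*, J. London Math. Soc. 8 (1933).

[We] L. Weis, *Operator-valued Fourier multiplier theorems and maximal $L_p$-regularity*, Math. Ann. 319 (2001).
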